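\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ones}{e}
\newcommand{\clconv}{\operatorname{cl\,conv}}
\newcommand{\col}{\operatorname{col}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\Ppoly}{\mathrm{P/poly}}

\title[Quadratics with indicators on almost every design]{On the hardness of convex quadratic optimization with indicators for almost every design}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study convex quadratic optimization with indicator variables when the Hessian is the Gram matrix of an $m\times n$ design with independent Gaussian entries. We show that these designs, usually regarded as the most benign, are worst cases with high probability. If $n^{\delta}\le m\le n^{2-\delta}$, every semidefinite description of the convex hull has size $2^{n^{\Omega(1)}}$, as does every semidefinite relaxation that is exact for best subset selection. Moreover, best subset selection is NP-hard as a function of the response alone, at sparsity levels where the restricted isometry property holds. If $n\ge 2m$, the design is universal: every bounded matrix of order $m^{1/13}$ appears, to exponential precision, after a suitable set of columns is regressed out. As a consequence, for polynomially bounded $n\ge 2m$, the optimal loss under a cardinality constraint cannot be approximated within a factor $2^{m^{1/14}}$ unless $\NP\subseteq\Ppoly$, even with unlimited preprocessing of the design.
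\end{abstract}

\maketitle

\section{Introduction}

Let $Q\in\R^{n\times n}$ be positive semidefinite, let $\ones$ be the vector of ones, and let $\circ$ be the entrywise product. Many problems in sparse estimation ask for the minimum of a linear function over the set
\[
X(Q)=\left\{(x,z,t)\in\R^n\times\{0,1\}^n\times\R:\ t\ge x^\top Qx,\ x\circ(\ones-z)=0\right\}.
\]
The leading example is best subset selection. For a design $F\in\R^{m\times n}$, a response $y\in\R^m$ and a set $S$ of columns, let $L(S)=\min_x\|y-F_Sx\|^2$. The penalized and the constrained versions of the problem are
\begin{align}
\zeta(y)&=\min_{S}\ L(S)+|S|,\label{eq:pen}\\
\zeta_r(y)&=\min_{|S|\le r}\ L(S).\label{eq:con}
\end{align}
Other positive penalties reduce to \eqref{eq:pen} by scaling $y$. Problem \eqref{eq:pen} is the minimization of
\begin{equation}\label{eq:obj}
t-2y^\top Fx+\|y\|^2+\ones^\top z
\end{equation}
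over $X(F^\top F)$.

This set depends on the design but not on the response. Convexification is thus a form of preprocessing: a single description of $\clconv X(Q)$ serves all responses. Wei, Atamt\"urk, G\'omez and K\"u\c{c}\"ukyavuz \cite{WAGK} proved that, for $Q\succ0$, the hull is given by one semidefinite constraint of order $n+1$ together with a polytope $P$ built from the inverses of the principal submatrices of $Q$. They proposed to obtain strong relaxations by studying $P$. Compact descriptions of the hull are known when $Q$ is diagonal \cite{FG}, of rank one \cite{AG}, tridiagonal \cite{LFGK}, or supported on a tree with few leaves \cite{CFGHL}. The Stieltjes case is studied through $P$ in \cite{LAGK}. The Gram matrix of a regression data set rarely has any of these structures.

On the negative side, best subset selection is NP-hard \cite{Nat} and hard to approximate \cite{FKT}. Zhang, Wainwright and Jordan \cite{ZWJ} showed that hardness persists for one fixed design in each dimension, with the instance encoded in the response. All of these designs are built for the reduction. Gupte, Vafa and Vaikuntanathan \cite{GVV} therefore ask which designs are hard.

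One could hope that hard designs are exceptional. Gaussian designs satisfy the restricted isometry property \cite{CT}, and mixed-integer methods solve large instances with such designs to optimality \cite{BKM,BVP}. The existing evidence of hardness for random instances applies to particular classes of algorithms \cite{GZ}, or rests on assumptions about lattices or sparse principal components \cite{GVV,BDT}. It concerns regimes in which $\ell_1$ methods are not known to succeed. To our knowledge, neither NP-hardness nor a superpolynomial lower bound on the size of the hull has been proved for designs with independent entries.

\subsubsection*{Contributions and outline}
We show that almost every design is hard. Section~\ref{sec:prelim} collects the tools.

In \S\ref{sec:sparse} we treat Gaussian designs with $n^\delta\le m\le n^{2-\delta}$, a range that includes positive definite Hessians with condition number close to one. We prove, without complexity assumptions, that every semidefinite relaxation solving \eqref{eq:pen} for all responses has size $2^{n^{\Omega(1)}}$. The relaxation may depend on $F$ in any way. We also reduce the maximum cut problem to \eqref{eq:pen} by changing only the response. The optimal supports in this reduction have size just above $\sqrt m$.

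In \S\ref{sec:universal} we treat designs with $n\ge2m$. We prove that they contain every small design to exponential precision, and we deduce an exponential approximation gap for \eqref{eq:con}. In \S\ref{sec:preprocessing} we state the consequences for algorithms, and \S\ref{sec:conclusion} discusses the limits of the results.

Both arguments start from one observation. A submatrix of a random design is again random, but a suitable response can force chosen columns into the model, and regressing these columns out changes the correlations among the others. There are so many ways to choose them that the remaining correlations can be prescribed.

Three earlier ideas are related. Hardness for a fixed matrix with a varying target goes back to Bruck and Naor \cite{BN}. Braun, Fiorini and Pokutta \cite{BFP} bound the extension complexity of random stable set polytopes by locating a hard gadget as an induced subgraph. The approximation of every target by some subset of a random collection appears in Lueker's theorem on subset sums \cite{Lue} and in its application to pruning random networks \cite{Pen}.

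\section{Notation and Preliminaries}\label{sec:prelim}

Let $[n]=\{1,\dots,n\}$. We write $\|\cdot\|$ for the Euclidean and spectral norms, and $\|\cdot\|_\infty$ for the largest absolute entry. For a design, $F_S$ consists of the columns $f_j$ with $j\in S$, and $\Pi_S$ is the orthogonal projection onto $\col(F_S)$. For a symmetric matrix, $\Sigma_S$ is a principal submatrix.

A \emph{Gaussian design} has independent standard normal entries. An event holds \emph{with high probability} if its probability tends to one as $m\to\infty$. All estimates are claimed for sufficiently large $m$.

\begin{definition}
Let $H$ and $T$ be disjoint sets of columns. Let the columns of $U_H$ be an orthonormal basis of $\col(F_H)^\perp$, chosen as a measurable function of $F_H$. The matrix $U_H^\top F_T$ is a \emph{minor} of $F$.
\end{definition}

The Gram matrix of the minor is the Schur complement $F_T^\top(I-\Pi_H)F_T$. For every $S$ disjoint from $H$,
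\begin{equation}\label{eq:minor}
L(H\cup S)=\min_x\|U_H^\top y-U_H^\top F_Sx\|^2 .
\end{equation}

\begin{example}
Let $f_1,f_2,f_3$ be unit vectors with $f_1^\top f_2=0$, $f_1^\top f_3=a$ and $f_2^\top f_3=b$. For $H=\{3\}$ and $T=\{1,2\}$, the Gram matrix of the minor is
\[
\begin{pmatrix}1-a^2&-ab\\-ab&1-b^2\end{pmatrix}.
\]
Selecting $f_3$ according to the sign of $ab$ gives the first two columns a correlation of either sign.\qed
\end{example}

The \emph{restricted isometry constant} of a matrix $\Phi$ is
\[
\delta_j(\Phi)=\max_{|S|\le j}\|\Phi_S^\top\Phi_S-I\|.
\]
If $S$ and $S'$ are disjoint and $|S\cup S'|\le j$, then $\|\Phi_S^\top\Phi_{S'}\|\le\delta_j(\Phi)$.

\begin{lemma}[{\cite{CT}; see \cite[Chapter 9]{FR}}]\label{lem:rip}
There is a constant $C_0$ with the following property. If $F$ is an $m\times n$ Gaussian design, $n\ge2$, and $\delta=C_0\sqrt{(j\log n)/m}\le1$, then $\delta_j(F/\sqrt m)\le\delta$ with probability at least $1-2/n$.
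\end{lemma}

A set has a \emph{semidefinite description of size $R$} if it is the projection of a set defined by linear equations and one linear matrix inequality of order $R$. Linear and conic quadratic formulations are special cases. The \emph{psd rank} of a nonnegative matrix $M$ is the least order of positive semidefinite matrices $Y_i,Z_j$ with $M_{ij}=\langle Y_i,Z_j\rangle$.

\begin{lemma}[\cite{GPT}]\label{lem:factor}
Let $K$ have a semidefinite description of size $R$, let $p_j\in K$, and let the affine functions $g_i$ be nonnegative on $K$. Then the matrix $(g_i(p_j))$ has psd rank at most $R+1$.
\end{lemma}
\begin{proof}
Restrict to the affine hull of the feasible set and to the smallest face of the semidefinite cone containing its matrices. The matrix inequality $\mathcal A(p,w)\succeq0$ is then strictly feasible. By duality, $g_i(p)=\langle Y_i,\mathcal A(p,w)\rangle+\lambda_i$ on the feasible set, with $Y_i\succeq0$ and $\lambda_i\ge0$.
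\end{proof}

In the next lemma, expectations are over uniform $u\in\{0,1\}^d$. A function $\mu$ on $\{0,1\}^d$ is a \emph{pseudo-density of degree $d$} if $\E\mu=1$ and $\E\mu g^2\ge0$ for all polynomials $g$ of degree at most $d/2$. Part (a) builds on work of Grigoriev \cite{Gri}.

\begin{lemma}[{Lee, Raghavendra and Steurer \cite[Theorems 5.3 and 3.8]{LRS}}]\label{lem:lrs}\leavevmode
\begin{enumerate}
\item[(a)] For odd $d\ge3$ there is a pseudo-density $\mu$ of degree $d$ with $\|\mu\|_\infty\le d^{3/2}$ and $\E\,\mu(u)(\sum_iu_i-d/2)^2=0$.
\item[(b)] There is a constant $c_0>0$ with the following property. Let $\mu$ be a pseudo-density of degree $d$, and let $f:\{0,1\}^d\to[0,1]$ satisfy $\E\mu f<-\eta$ for some $\eta\in(0,1]$. For $N\ge2d$, the matrix with entries $f(u_I)$, indexed by the $d$-element sets $I\subseteq[N]$ and by $u\in\{0,1\}^N$, has psd rank at least
\[
\left(\frac{c_0\eta N}{d^3\|\mu\|_\infty\log N}\right)^{d/4}\left(\frac{\eta}{\|\mu\|_\infty}\right)^{3/2}\sqrt{\E f}.
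\]
\end{enumerate}
\end{lemma}

\section{Hardness in the sparse regime}\label{sec:sparse}

Throughout this section we fix $\gamma\in(0,1/4]$ and let
\begin{equation}\label{eq:range}
m^{1/2+2\gamma}\le n\le m^{1/\gamma},\qquad N=\lfloor m^{\gamma/30}\rfloor .
\end{equation}
For every fixed $\delta>0$, a small enough $\gamma$ covers all shapes with $n^\delta\le m\le n^{2-\delta}$. For a set $K\supseteq X(F^\top F)$, let $\zeta_K(y)$ be the infimum of \eqref{eq:obj} over $K$.

\begin{theorem}\label{thm:sparse}
Let $F$ be an $m\times n$ Gaussian design satisfying \eqref{eq:range}. With high probability, both statements below hold.
\begin{enumerate}
\item[(i)] To each graph $G$ on $[N]$ one can assign a response $y_G$, affine in the adjacency matrix and of norm at most $m^2$, with the following property. If $L(S)+|S|\le\zeta(y_G)+3m^{-1/2}$, then $|S|=O(m^{1/2+\gamma})$ and $S\cap[N]$ is one side of a maximum cut of $G$.
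\item[(ii)] If $K\supseteq X(F^\top F)$ satisfies $\zeta_K(y)\ge\zeta(y)-m^{-1/2}$ for all $y$, then every semidefinite description of $K$ has size at least $2^{N^{1/7}}$. In particular, this holds for $K=\clconv X(F^\top F)$.
\end{enumerate}
\end{theorem}

In \S\ref{sec:steer} we construct a minor with prescribed correlations. We prove part (i) in \S\ref{sec:encode} and part (ii) in \S\ref{sec:size}.

\subsection{A minor with prescribed correlations}\label{sec:steer}

Let $k=N(N+1)/2\le N^2$ and $T=[k]$. Write a vector $v\in\{0,1\}^T$ as $v=(u,w)$, with first coordinates $u_1,\dots,u_N$ and remaining coordinates $w_{ij}$, $1\le i<j\le N$. We use Rosenberg's penalty \cite{Ros},
\[
\psi(v)=\sum_{i<j}\left(u_iu_j-2u_iw_{ij}-2u_jw_{ij}+3w_{ij}\right)=v^\top Av+3\sum_{i<j}w_{ij}.
\]
Call $v$ \emph{consistent} if $w_{ij}=u_iu_j$ for all $i<j$. Then $\psi(v)=0$ if $v$ is consistent, and $\psi(v)\ge1$ otherwise. The symmetric matrix $A$ has zero diagonal. Above the diagonal it has $\binom N2$ entries equal to $1/2$, has $2\binom N2$ entries equal to $-1$, and is zero elsewhere. Its absolute row sums give $\|A\|\le 3N/2$.

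Set
\[
h=\left\lceil \frac{m^{1/2+\gamma}}{N^2}\right\rceil,\qquad s=5h\binom N2,\qquad \epsilon=\frac{4h}{\pi(m-s)} .
\]
Then $s=\Theta(m^{1/2+\gamma})$ and $\epsilon=\Theta(s/(mN^2))$. Since $N^{30}\le m^\gamma\le m^{1/4}$, we have
\begin{equation}\label{eq:eps}
m^{-1/2}\le\epsilon N^{-8},\qquad \epsilon\le N^{-20},\qquad s\ge 3k,\qquad n\ge k+4s .
\end{equation}
Rescaling the design changes neither $L(S)$ nor the sizes in part (ii). We may therefore work with $\Phi=F/\sqrt{m-s}$.

\begin{proposition}\label{prop:steer}
With high probability, $\delta_{3s}(\Phi)\le1/(10N)$, and there is a set $H\subseteq[n]\setminus T$ with $|H|=s$ such that
\begin{equation}\label{eq:Sigma}
\Sigma:=\Phi_T^\top(I-\Pi_H)\Phi_T=I+\epsilon A+E,\qquad \|E\|\le\epsilon N^{-10}.
\end{equation}
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:rip}, with high probability $\delta_{3s}(F/\sqrt m)\le\delta$, where
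\[
\delta=C_0\sqrt{(3s\log n)/m}=O(m^{-1/8}\sqrt{\log m})=o(N^{-12}).
\]
Since $s/m\le\delta$, this gives the bound on $\delta_{3s}(\Phi)$.

Write $F_T=OV$, where $V=(F_T^\top F_T)^{1/2}$ and $O$ has orthonormal columns. Given $F_T$, the vectors $g_j=O^\top f_j$, $j>k$, are independent standard normal vectors in $\R^k$.

For each pair $a<b$ with $A_{ab}\ne0$, we request $2h|A_{ab}|$ columns $j$ such that $g_{ja}g_{jb}$ has the sign opposite to $A_{ab}$. This makes $s$ requests in total. Scan the columns $j=k+1,k+2,\dots$, and accept a column if it meets the first open request. Let $H$ be the set of accepted columns. Each column is accepted with probability $1/2$. By Hoeffding's inequality, the scan ends within $4s$ columns with probability at least $1-e^{-s/2}$.

For the analysis, let the scan run on an infinite sequence of standard normal vectors. The accepted vectors are then independent, and each is standard normal conditioned on the sign of one product $g_ag_b$. For such a vector $g$, the matrix $\E gg^\top$ differs from $I$ only in positions $(a,b)$ and $(b,a)$, where it equals $\pm2/\pi$. Each entry of $gg^\top$ has variance at most $3$. Hence $\Gamma=\sum_{j\in H}g_jg_j^\top$ satisfies
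\[
\E\Gamma=sI-\frac{4h}{\pi}A,\qquad \E\|\Gamma-\E\Gamma\|^2\le3sk^2 .
\]
Summing the variances of the entries also gives $\E\|V^2/m-I\|^2\le2k^2/m$. By Markov's inequality, with high probability
\[
\|\Gamma-\E\Gamma\|\le N^3\sqrt s,\qquad \|V/\sqrt m-I\|\le\|V^2/m-I\|\le N^3/\sqrt m .
\]
In particular, $\|\Gamma\|=O(s)$.

We have $\Gamma=O^\top F_HF_H^\top O$ and $\|(F_H^\top F_H/m)^{-1}-I\|\le2\delta$. Therefore
\[
\|m\,O^\top\Pi_HO-\Gamma\|\le2\delta\|\Gamma\|=O(\delta s).
\]
Measuring errors in the spectral norm, we obtain
\begin{align*}
F_T^\top(I-\Pi_H)F_T&=V(I-O^\top\Pi_HO)V\\
&=mI-\Gamma+O(\delta s+N^3\sqrt m)\\
&=(m-s)I+\frac{4h}{\pi}A+O(\delta s+N^3\sqrt m).
\end{align*}
Divide by $m-s$. The two error terms become $O(\delta N^2\epsilon)$ and $O(N^5m^{-\gamma}\epsilon)$, and both are $o(\epsilon N^{-10})$.
\end{proof}

For the rest of this section, we fix a design and a set $H$ as in Proposition~\ref{prop:steer}. The remaining arguments are deterministic.

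\subsection{Encoding binary quadratic functions}\label{sec:encode}

Call $q(u)=\sum_iq_iu_i+\sum_{i<j}q_{ij}u_iu_j$ \emph{normalized} if the absolute values of its coefficients sum to at most $1/4$. Let
\[
\bar q(v)=\sum_iq_iu_i+\sum_{i<j}q_{ij}w_{ij},\qquad q^*=\min_{u\in\{0,1\}^N}q(u)\le0 .
\]
The function $\psi+\bar q$ equals $q(u)$ at consistent points and is at least $3/4$ at all other binary points. Its minimum is therefore $q^*$.

Define $\ell\in\R^T$ by $\ell^\top v=3\sum_{i<j}w_{ij}+\bar q(v)$. Then $\|\ell\|_\infty\le4$ and $v^\top Av+\ell^\top v=\psi(v)+\bar q(v)$. Set
\begin{equation}\label{eq:response}
c=\ones-\tfrac{\epsilon}{2}\ell,\qquad y_q=s\,\Phi_H\ones+(I-\Pi_H)\Phi_T\Sigma^{-1}c,\qquad C_q=s+c^\top\Sigma^{-1}c .
\end{equation}
Since $\|\Sigma-I\|\le2\epsilon N$, we have $c^\top\Sigma^{-1}c\le2k$ and $\|\Sigma^{-1}c\|\le2N$.

\begin{proposition}\label{prop:encode}
Let $q$ be normalized, and let the response be $y_q$.
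\begin{enumerate}
\item[(a)] If $S\subseteq T$ has indicator vector $v$, then
\[
\left|L(H\cup S)+|H\cup S|-C_q-\epsilon\big(\psi(v)+\bar q(v)\big)\right|\le2\epsilon N^{-8}.
\]
\item[(b)] If $L(S)+|S|\le\zeta(y_q)+1/2$, then $H\subseteq S\subseteq H\cup T$.
\end{enumerate}
Consequently, $|\zeta(y_q)-C_q-\epsilon q^*|\le2\epsilon N^{-8}$.
\end{proposition}
\begin{proof}
(a) We have $\Phi_T^\top(I-\Pi_H)y_q=c$ and $\|(I-\Pi_H)y_q\|^2=c^\top\Sigma^{-1}c$. By \eqref{eq:minor},
\[
L(H\cup S)+|H\cup S|=C_q+|S|-c_S^\top\Sigma_S^{-1}c_S .
\]
Let $\Delta=\Sigma_S-I$. Then $\Sigma_S^{-1}=I-\Delta+O(\epsilon^2N^2)$ and $\|c_S-\ones\|\le2\epsilon N$. Hence
\begin{align*}
c_S^\top\Sigma_S^{-1}c_S&=|S|-\epsilon\ell^\top v-\ones^\top\Delta\ones+O(\epsilon^2N^4)\\
&=|S|-\epsilon\big(\psi(v)+\bar q(v)\big)-v^\top Ev+O(\epsilon^2N^4).
\end{align*}
The claim follows from $|v^\top Ev|\le\epsilon N^{-8}$ and \eqref{eq:eps}.

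(b) The set $H$ has value $C_q\le s+2k$. Thus $|S|\le s+2k$ and $|S\cup H\cup T|\le3s$, so the bound $\delta_{3s}(\Phi)\le1/(10N)$ applies to all sets used below.

Write $y_q=\Phi x^0$, where $x^0$ is supported on $H\cup T$ and
\[
x^0_T=\Sigma^{-1}c,\qquad x^0_H=s\ones-(\Phi_H^\top\Phi_H)^{-1}\Phi_H^\top\Phi_Tx^0_T .
\]
The last term has norm at most $1$, so every entry of $x_H^0$ is at least $s-1$. If $H\not\subseteq S$, then $L(S)\ge(s-1)^2/2>s+2k+1$, a contradiction. Thus $H\subseteq S$.

Suppose that $J=S\setminus(H\cup T)$ is nonempty. Let $S_0=S\setminus J$ and $\rho=(I-\Pi_{S_0})y_q$. Then $\|\rho\|^2=L(S_0)\le L(H)\le2N^2$. Moreover, $\rho=\Phi\xi$ with $\xi$ supported on $H\cup T$, so $\|\xi\|\le2N$. As $\rho$ is orthogonal to $\col(\Phi_{S_0})$, every $x$ supported on $S$ satisfies
\[
\|\rho-\Phi x\|^2\ge\|\rho\|^2-\frac{2}{10N}\|\xi\|\,\|x_J\|+\frac12\|x_J\|^2\ge\|\rho\|^2-0.08 .
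\]
Therefore $L(S)+|S|\ge L(S_0)+|S_0|+0.92$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}(i)]
The polynomial
\[
q(u)=-\frac1{8N^2}\sum_{\{i,j\}\in E(G)}(u_i+u_j-2u_iu_j)
\]
is normalized. Let $y_G=y_q$. By \eqref{eq:response}, this vector is affine in the adjacency matrix and has norm $O(s^{3/2})\le m^2$.

Let $S$ be within $3m^{-1/2}\le3\epsilon N^{-8}$ of the optimum. By Proposition~\ref{prop:encode}, $H\subseteq S\subseteq H\cup T$, and the indicator vector $v$ of $S\cap T$ satisfies $\psi(v)+\bar q(v)\le q^*+7N^{-8}$. Hence $v$ is consistent, and the cut defined by $u$ is within $56N^{-6}<1$ of the maximum.
\end{proof}

\begin{remark}
The responses \eqref{eq:response} are noiseless combinations of $s+k$ columns, and $\ell_1$ minimization recovers their coefficients \cite{CT}. The difficulty is to decide which of the coefficients near the selection threshold to keep. Since $\zeta(y)=\min_r\{\zeta_r(y)+r\}$, the reduction also applies to \eqref{eq:con} with $r=O(m^{1/2+\gamma})$.\qed
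\end{remark}

\subsection{The size of convex relaxations}\label{sec:size}

Identity \eqref{eq:Sigma} is only approximate. We absorb its error in the epigraph variable $t$, which produces a slack matrix that is exactly of the form required by Lemma~\ref{lem:lrs}.

\begin{proof}[Proof of Theorem~\ref{thm:sparse}(ii)]
For $u\in\{0,1\}^N$, let $v$ be its consistent extension. Define $p_u=(x,z,t)$ by
\begin{gather*}
x_T=v,\qquad x_H=s\ones-(\Phi_H^\top\Phi_H)^{-1}\Phi_H^\top\Phi_Tv,\qquad z_T=v,\qquad z_H=\ones,\\
t=s^2\|\Phi_H\ones\|^2+v^\top(I+\epsilon A)v+\epsilon N^{-8},
\end{gather*}
with all other coordinates equal to zero. Then $\Phi x=s\Phi_H\ones+(I-\Pi_H)\Phi_Tv$. Thus
\[
\|\Phi x\|^2=s^2\|\Phi_H\ones\|^2+v^\top\Sigma v\le t,
\]
and $p_u\in X(\Phi^\top\Phi)\subseteq K$.

Let $q$ be normalized. We have
\[
y_q^\top\Phi x=s^2\|\Phi_H\ones\|^2+c^\top v,\qquad \|y_q\|^2=s^2\|\Phi_H\ones\|^2+c^\top\Sigma^{-1}c .
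\]
Substituting, the objective \eqref{eq:obj} for the response $y_q$ takes the value
\[
C_q+\epsilon q(u)+\epsilon N^{-8}
\]
at $p_u$. By Proposition~\ref{prop:encode}, \eqref{eq:eps} and the hypothesis on $K$, the same objective is at least $C_q+\epsilon q^*-3\epsilon N^{-8}$ on all of $K$. This valid inequality has slack
\begin{equation}\label{eq:slack}
\epsilon\left(q(u)-q^*+4N^{-8}\right)
\end{equation}
at $p_u$.

Let $d$ be the largest odd integer not exceeding $N^{1/7}$, and define on $\{0,1\}^d$
\[
f_0(u)=\frac1{d^2}\left(\Big(\sum_{i=1}^du_i-\frac d2\Big)^2-\frac14\right),\qquad f=f_0+32N^{-8}.
\]
The minimum of $f_0$ is $0$. The multilinear expansion of $f_0-f_0(0)$ has coefficients of total absolute value $2d(d-1)/d^2\le2$. For each $d$-element set $I\subseteq[N]$, the polynomial $q_I(u)=(f_0(u_I)-f_0(0))/8$ is therefore normalized, and its slack \eqref{eq:slack} equals $(\epsilon/8)f(u_I)$.

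By Lemma~\ref{lem:factor}, a description of $K$ of size $R$ shows that the matrix $(f(u_I))$ has psd rank at most $R+1$. On the other hand, $f$ takes values in $[0,1]$ and $\E f\ge1/(6d)$. The pseudo-density of Lemma~\ref{lem:lrs}(a) gives
\[
\E\mu f=-\frac1{4d^2}+32N^{-8}<-\frac1{8d^2}.
\]
Lemma~\ref{lem:lrs}(b) now yields
\[
R+1\ge\left(\frac{c_0N}{8d^{13/2}\log N}\right)^{d/4}\big(8d^{7/2}\big)^{-3/2}(6d)^{-1/2}.
\]
The base of the first factor is $\Omega(N^{1/14}/\log N)$ and tends to infinity. Hence $R\ge2^{N^{1/7}}$.
\end{proof}

\begin{remark}
Suppose that $m\ge n$, so that $Q=F^\top F\succ0$ almost surely. By \cite[Theorem 1]{WAGK}, $\clconv X(Q)$ is the projection of
\[
(z,W)\in P,\qquad \begin{pmatrix}W&x\\x^\top&t\end{pmatrix}\succeq0 .
\]
Here $P$ is the convex hull of the pairs formed by the indicator vector of $S$ and the matrix $Q_S^{-1}$ padded with zeros, over all $S\subseteq[n]$. Suppose $P$ is replaced by a polyhedral relaxation that keeps the bound for \eqref{eq:pen} exact for all responses. Under the conclusion of Theorem~\ref{thm:sparse}, that relaxation needs at least $2^{N^{1/7}}-n-1$ inequalities, even with additional variables.\qed
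\end{remark}

\section{Universality of wide designs}\label{sec:universal}

The minor of \S\ref{sec:sparse} is close to an orthogonal design, so it yields only a small gap. When $n\ge2m$, we can regress out nearly $m$ columns in exponentially many ways, and we obtain arbitrary minors. The parameters of \S\ref{sec:sparse} are not used in this section.

\subsection{Every small design is a minor}

\begin{theorem}\label{thm:universal}
Let $F$ be an $m\times n$ Gaussian design with $n\ge2m$, and let $k=\lfloor m^{1/13}\rfloor$. With high probability, for every $B\in[-1,1]^{k\times k}$ there are disjoint sets $H$ and $T$, of sizes $m-k$ and $k$, such that
\[
\|U_H^\top F_T-B\|_\infty\le2^{-k}.
\]
\end{theorem}

The proof has two steps. We first find many sets $H$ whose residual spaces are nearly orthogonal. We then show that the corresponding minors behave as if they were pairwise independent. Let $\rho=m^{-1/3}$.

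\begin{lemma}\label{lem:many}
Let $1\le D\le m^{1/13}$ and $n\ge 2m$. There is a deterministic family $\mathcal H$ of $\lceil\exp(m^{1/4})\rceil$ subsets of $[\lfloor3m/2\rfloor]$, each of size $m-D$, such that with high probability $\|U_H^\top U_{H'}\|\le\rho$ for all distinct $H,H'\in\mathcal H$.
\end{lemma}
\begin{proof}
Let $\nu=\lfloor m/2\rfloor$, and group the first $2\nu$ columns into pairs. A word in $\{0,1\}^\nu$ selects one column from each pair. Adding the next $m-D-\nu$ columns gives a set of size $m-D$.

A Hamming ball of radius $\nu/4$ contains at most a fraction $e^{-\nu/8}$ of all words. The greedy Gilbert--Varshamov construction therefore gives at least $e^{\nu/8}$ words at pairwise distance at least $\nu/4$. Use $\lceil\exp(m^{1/4})\rceil$ of them to form $\mathcal H$.

Fix distinct $H,H'\in\mathcal H$, and condition on $F_{H\cap H'}$. The space $\col(F_{H\cap H'})^\perp$ has dimension at least $\nu/4$. The spaces $\col(F_H)^\perp$ and $\col(F_{H'})^\perp$ are independent, uniformly distributed $D$-dimensional subspaces of it. The norm $\|U_H^\top U_{H'}\|$ depends only on these subspaces, so we may take their bases to be uniformly random.

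For fixed unit vectors $a,b\in\R^D$, the tail bound for a coordinate of a random unit vector gives
\[
\Pr\big(|a^\top U_H^\top U_{H'}b|>\rho/2\big)\le2e^{-\nu\rho^2/32}.
\]
The spectral norm is at most twice the maximum of this expression over $a,b$ in a $1/4$-net of the sphere, and there is such a net with at most $9^D$ points \cite[Chapter 4]{Ver}. A union bound over the net and over all pairs $H,H'$ bounds the failure probability by
\[
2|\mathcal H|^2\,81^De^{-\nu\rho^2/32}=\exp\big(O(m^{1/4})-\Omega(m^{1/3})\big).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:hit}
Let $D,k\le m^{1/13}$, $B\in[-1,1]^{D\times k}$ and $2^{-D-1}\le\tau\le1$. Let $U_1,\dots,U_M\in\R^{m\times D}$ be fixed matrices with orthonormal columns, where $M\ge\frac12\exp(m^{1/4})$ and $\|U_i^\top U_j\|\le\rho$ for $i\ne j$. If $G$ is an $m\times k$ Gaussian design, then
\[
\Pr\big(\|U_i^\top G-B\|_\infty\le\tau\text{ for some }i\big)=1-o(1),
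\]
uniformly over these data.
\end{lemma}
\begin{proof}
Let $\mathcal E_i$ be the event for index $i$. The entries of $U_i^\top G$ are independent standard normal variables, so all $\mathcal E_i$ have the same probability $p$. The standard normal density exceeds $1/20$ on $[-2,2]$. Hence $p\ge(\tau/10)^{Dk}=\exp(-O(m^{3/13}))$, and $Mp\to\infty$.

Let $i\ne j$, and let $g$ be a column of $G$. The vector $\xi=(U_i^\top g,U_j^\top g)$ is normal with covariance $I+\Delta$, where the eigenvalues of $\Delta$ are plus and minus the singular values of $U_i^\top U_j$. Thus
\[
\det(I+\Delta)\ge(1-\rho^2)^D,\qquad I-(I+\Delta)^{-1}\preceq\rho I .
\]
On $[-2,2]^{2D}$, the ratio of the density of $\xi$ to the standard normal density is therefore at most
\[
(1-\rho^2)^{-D/2}\exp\big(\rho\|\xi\|^2/2\big)\le e^{5\rho D}.
\]
The $k$ columns are independent, so $\Pr(\mathcal E_i\cap\mathcal E_j)\le e^{5\rho Dk}p^2$. By Chebyshev's inequality, the probability that no $\mathcal E_i$ occurs is at most
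\[
\frac1{Mp}+e^{5\rho Dk}-1 .
\]
This tends to zero, because $\rho Dk\le m^{-1/3+2/13}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Take $D=k$. Condition on the first $\lfloor3m/2\rfloor$ columns, and assume that they satisfy the conclusion of Lemma~\ref{lem:many}. The other columns contain $\lfloor m/(2k)\rfloor$ disjoint blocks of size $k$, and these blocks are independent.

Fix $B\in[-1,1]^{k\times k}$ with entries that are multiples of $2^{-k}$. By Lemma~\ref{lem:hit}, for each block $T$ there is, with probability at least $1/2$, some $H\in\mathcal H$ with $\|U_H^\top F_T-B\|_\infty\le2^{-k-1}$. All blocks fail with probability at most $2^{-\lfloor m/(2k)\rfloor}$.

There are at most $2^{(k+2)k^2}$ such matrices $B$, and $k^4=o(m)$. Hence, with high probability, all of them are approximated. Every matrix in $[-1,1]^{k\times k}$ is within $2^{-k-1}$ of one of them.
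\end{proof}

\subsection{An exponential approximation gap}

Theorem~\ref{thm:universal} does not immediately give hardness of \eqref{eq:con}, because an optimal support could omit part of $H$ or use columns outside $H\cup T$. We now exclude both possibilities. The reduction is from the NP-complete problem of exact cover by triples \cite{GJ}: given a family $\mathcal F$ of three-element subsets of $[3N]$, decide whether some subfamily partitions $[3N]$.

\begin{theorem}\label{thm:gap}
Fix $C>1$, let $2m\le n\le m^C$, and let $N=\lfloor m^{1/50}\rfloor$. There is an integer $r=m-(1-o(1))m^{1/13}$ such that an $m\times n$ Gaussian design has the following property with high probability. One can label some columns with triples, and assign to each family $\mathcal F$ a response $y_{\mathcal F}$, affine in the indicator vector of $\mathcal F$ and of norm at most $2^{5n}$, so that:
\begin{enumerate}
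\item[(i)] if $\mathcal F$ contains an exact cover, then $\zeta_r(y_{\mathcal F})\le4^{-m^{1/14}}$;
\item[(ii)] if $|S|\le r$ and $L(S)<1/49$, then the labels of the columns in $S$ form an exact cover contained in $\mathcal F$.
\end{enumerate}
\end{theorem}
\begin{proof}
\emph{A fixed hard design.} We use a variant of the construction in \cite{ZWJ}. Let $\theta=\binom{3N}3$. For each triple $\alpha\subseteq[3N]$, introduce variables $x_{\alpha,0},x_{\alpha,1},x_{\alpha,2}$, and label the last one with $\alpha$. Let $B_0x=y_0$ be the system
\begin{align*}
x_{\alpha,0}+x_{\alpha,1}+x_{\alpha,2}&=1&&\text{for each triple }\alpha,\\
x_{\alpha,1}+x_{\alpha,2}&=\mathbf 1[\alpha\in\mathcal F]&&\text{for each triple }\alpha,\\
\textstyle\sum_{\alpha\ni i}x_{\alpha,2}&=1&&\text{for each }i\in[3N].
\end{align*}
Only $y_0$ depends on $\mathcal F$. An exact cover gives a binary solution with $\theta$ nonzero entries.

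Conversely, suppose that $x$ has at most $\theta$ nonzero entries and $\|B_0x-y_0\|<1/3$. By the first group of equations, each triple has exactly one nonzero variable, and its value lies in $(2/3,4/3)$. By the second group, $x_{\alpha,2}\ne0$ implies $\alpha\in\mathcal F$. By the third, each $i$ lies in exactly one triple with $x_{\alpha,2}\ne0$. Thus the labels of the support of $x$ form an exact cover contained in $\mathcal F$.

Set
\[
D=2\lfloor m^{1/13}/2\rfloor,\qquad k=3\theta,\qquad r=m-D+\theta,\qquad \sigma=2^{-D/2}.
\]
Since $\theta=O(m^{3/50})$, we have $\theta\log n=o(D)$. Define $B\in\R^{D\times k}$ and $\bar y\in\R^D$ by
\[
B=\begin{pmatrix}B_0\\ \sigma I\\0\end{pmatrix},\qquad \bar y=\begin{pmatrix}y_0\\0\\0\end{pmatrix}.
\]
All their nonzero entries lie in the first $D/2$ rows.

\emph{Choice of the minor.} Let $T$ consist of the last $k$ columns of $F$, and let $\mathcal H$ be as in Lemma~\ref{lem:many}. For $H\in\mathcal H$, put $W=U_H^\top F_{[n]\setminus(H\cup T)}$. Let $W_1$ and $W_2$ be its first and last $D/2$ rows. Call $H$ \emph{regular} if
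\begin{equation}\label{eq:regular}
\|W_1x'\|\le\sqrt3\,\|W_2x'\|\quad\text{for all $x'$ with at most $\theta$ nonzero entries.}
\end{equation}
For fixed $H$, the matrix $W$ is a Gaussian design with at least $m$ columns. By Lemma~\ref{lem:rip}, both $\sqrt{2/D}\,W_1$ and $\sqrt{2/D}\,W_2$ have $\delta_\theta\le1/2$ with probability at least $1-4/m$. This implies \eqref{eq:regular}. By Markov's inequality, at least half of the sets in $\mathcal H$ are regular with probability at least $1-8/m$.

This event and the event of Lemma~\ref{lem:many} do not involve $F_T$. Condition on the columns outside $T$, and apply Lemma~\ref{lem:hit} to the regular sets with $G=F_T$ and $\tau=2^{-D}$. With high probability there is a regular $H$ such that
\[
U_H^\top F_T=B+E,\qquad \|E\|\le D2^{-D}.
\]
The columns in $T$ inherit the labels of the variables.

\emph{Forcing $H$.} With high probability $\|F\|_\infty\le n$, and
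\begin{equation}\label{eq:dist}
\|(I-\Pi_S)F_{H'}\ones\|\ge2^{-3n}\quad\text{for all $S,H'\subseteq[n]$ with $|S|<m$, $H'\not\subseteq S$.}
\end{equation}
To see this, fix $S$, $H'$ and $j\in H'\setminus S$, and condition on all columns except $f_j$. The component of $F_{H'}\ones$ along a unit vector orthogonal to $\col(F_S)$ is normal with variance one. So the inequality fails with probability at most $2^{-3n}$, and there are at most $4^n$ pairs $(S,H')$.

Define
\[
y_{\mathcal F}=2^{4n}F_H\ones+U_H\bar y .
\]
This vector is affine in the indicator vector of $\mathcal F$ and has norm at most $2^{5n}$.

\emph{Proof of (i).} Let $x$ be the binary solution given by an exact cover, and let $S$ be the union of $H$ and its support. Then $|S|=r$. By \eqref{eq:minor},
\[
L(S)\le\|(B+E)x-\bar y\|^2\le(\sigma+\|E\|)^2\theta\le4\theta\,2^{-D}\le4^{-m^{1/14}} .
\]

\emph{Proof of (ii).} If $H\not\subseteq S$, then \eqref{eq:dist} gives $\sqrt{L(S)}\ge2^n-\sqrt D\ge1$, a contradiction. Hence $H\subseteq S$ and $|S\setminus H|\le\theta$. By \eqref{eq:minor}, there is a vector $(x,x')$ supported on $S\setminus H$ with
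\[
\|(B+E)x+Wx'-\bar y\|<1/7 .
\]
Let $\beta=\|Bx-\bar y\|$, and note that $\beta\ge\sigma\|x\|$. Let $\beta_1$ and $\beta_2$ be the norms of the two halves of $Bx+Wx'-\bar y$. Then $\beta_2=\|W_2x'\|$, and \eqref{eq:regular} gives
\[
\beta\le\beta_1+\sqrt3\,\beta_2\le2\|Bx+Wx'-\bar y\| .
\]
Also, $\|Ex\|\le D2^{-D/2}\beta\le\beta/14$. Consequently $1/7>\beta/2-\beta/14$, that is, $\beta<1/3$.

Thus $\|B_0x-y_0\|<1/3$. As shown above, $x$ has exactly $\theta$ nonzero entries, so its support is $S\setminus H$, and the labels of this support form an exact cover contained in $\mathcal F$.
\end{proof}

\section{Algorithms with preprocessing}\label{sec:preprocessing}

We model unlimited preprocessing by a Boolean circuit that may depend arbitrarily on the design. Its input is a rational response and its output is a support. Its size is required to be polynomial in $m$ and in the length of the input.

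\begin{corollary}\label{cor:circuits}
Each of the following statements implies $\NP\subseteq\Ppoly$.
\begin{enumerate}
\item[(a)] For some sequence of designs, one for each large $m$, that satisfy the conclusion of Theorem~\ref{thm:sparse}, polynomial-size circuits solve \eqref{eq:pen} within additive error $m^{-1/2}$.
\item[(b)] For some sequence of designs, one for each large $m$, that satisfy the conclusion of Theorem~\ref{thm:gap}, polynomial-size circuits solve \eqref{eq:con}, with the value of $r$ given there, within a factor $2^{m^{1/14}}$.
\end{enumerate}
\end{corollary}
\begin{proof}
In both theorems the response is an affine function of the instance, with coefficients of absolute value at most $2^{O(n)}$. Store these coefficients, rounded to polynomially many binary digits, in the circuit. The circuit can then compute the response with error at most $2^{-m}$. For every $S$, the function $y\mapsto\sqrt{L(S)}$ is $1$-Lipschitz.

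In case (a), rounding changes the value of each support by at most $m^{-1/2}$. The returned support is within $3m^{-1/2}$ of $\zeta(y_G)$, so it yields a maximum cut.

In case (b), suppose that $\mathcal F$ contains an exact cover. The optimum for the rounded response is at most $4\cdot4^{-m^{1/14}}$, so the returned support has loss $o(1)$ for $y_{\mathcal F}$. Its labels form an exact cover. The circuit decides the instance by checking whether the labels form an exact cover contained in $\mathcal F$.

In both cases $m$ is polynomial in the size of the instance.
\end{proof}

\begin{remark}
The set $H$ in Theorem~\ref{thm:gap} is obtained nonconstructively. The set $H$ in Theorem~\ref{thm:sparse} is found by a single scan of the signs of the numbers $g_{ja}$. With high probability all of these numbers exceed $n^{-3}$ in absolute value, so $O(\log m)$ digits of each entry of $F$ determine $H$ and approximate $y_G$ well enough. The reduction in Theorem~\ref{thm:sparse}(i) therefore runs in polynomial time on a freshly sampled design.\qed
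\end{remark}

\section{Conclusion}\label{sec:conclusion}

The intractability of best subset selection, and the large size of the associated convex hull, are properties of almost every Gaussian design in a wide range of shapes. They persist for nearly orthogonal designs and under arbitrary preprocessing. Compact exact convexifications must therefore rely on special structure of the Hessian or on a restricted class of objectives.

The results have limits. The design is random, but the response is adversarial, so we do not prove hardness for responses drawn from a statistical model. The gap in Theorem~\ref{thm:sparse} is polynomially small. The exponential gap in Theorem~\ref{thm:gap} requires sparsity close to $m$ and very large coefficients. We have not optimized the exponents. Finally, the construction in \S\ref{sec:steer} needs the shift of order $s/m$ to dominate random correlations of order $m^{-1/2}$. The cases of sparsity below $\sqrt m$, and of $m\ge n^2$, remain open.

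\end{document}
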